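\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem*{thmnn}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\def\F{\mathbb{F}}\def\E{\mathbb{E}}\def\U{\mathcal{U}}\def\K{\mathcal{K}}
\def\T{\mathcal{T}}\def\W{\mathcal{W}}\def\cL{\mathcal{L}}\def\cH{\mathcal{H}}
\def\eps{\varepsilon}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\term}{term}

\title{Testing Monotone DNF Requires Polynomially Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the problem of testing, with membership queries and under the uniform distribution, whether a Boolean function is a monotone DNF with $s$ terms. Known testers make $\tilde O(s)$ queries at constant distance, while known lower bounds are polylogarithmic in $s$. Parnas, Ron and Samorodnitsky asked whether $\polylog s$ queries suffice if the tester only has to reject functions that are far from having $O(s)$ terms.

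We show that the answer is no. For an absolute constant $c>0$ and infinitely many $s$, it takes $s^c$ queries to distinguish $s$-term monotone DNFs from monotone functions at constant distance from every DNF with $s^{1+c}$ terms. For every large $s$, the same holds with $c=1/(\log\log s)^{O(1)}$. Both bounds apply to adaptive testers with two-sided error.
\end{abstract}

\section{Introduction}

Monotone DNF formulas are one of the basic classes of learning theory. Such a formula is a hypergraph on its variables, and a membership query reveals whether a set of vertices contains an edge. The cost of learning the formula grows with its number of terms, so one would like to check cheaply that this number is small before learning begins. Parnas, Ron and Samorodnitsky \cite{PRS} showed that $s$-term monotone DNFs can be tested at distance $\eps$ with $\tilde O(s^2/\eps)$ queries, regardless of the number of variables. This bound was later improved to $\tilde O(s/\eps)$ \cite{Bsh}.

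These testers pay for every term, although an estimate of the number of terms might be expected to need only a small sample of them. The authors of \cite{PRS} asked whether the dependence on $s$ becomes polylogarithmic if the tester need only reject functions that are far from having $Cs$ terms, or possibly $s^C$ terms, for a constant $C$.

\begin{center}
\emph{Can the number of terms of a monotone DNF be tested, even approximately,\\ with a polylogarithmic number of queries?}
\end{center}

\paragraph{Our results.} We prove that a polynomial dependence on $s$ is necessary. This remains true when the input is promised to be monotone and the tester is given a polynomial slack.

\begin{thmnn}
There are constants $c,\eps>0$ such that, for infinitely many $s$, distinguishing $s$-term monotone DNFs from monotone functions that are $\eps$-far from every $s^{1+c}$-term DNF requires $s^c$ queries.
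\end{thmnn}

The proof uses a recent construction of multiplicative locally testable codes \cite{MLTC}. Our second bound holds for all large $s$ and does not depend on that construction.

\begin{thmnn}
There is a constant $\eps>0$ such that, for every large $s$, the same statement holds with $c=1/(\log\log s)^{O(1)}$.
\end{thmnn}

Either theorem answers the question of \cite{PRS} negatively for $Cs$ terms, for every constant $C$. The first also does so for $s^C$ terms when $C$ is close to $1$. We do not resolve the case of $s^C$ terms for large $C$, nor do we determine the best exponent $c$.

\paragraph{Technical overview.} A natural way to count terms is to sample a satisfying input, find a term that it satisfies, and estimate the measure of the inputs that only this term covers. We build formulas in which these inputs form well-separated clusters, and a tester that is handed one cluster cannot find another. In the no-instances each term has one cluster. In the yes-instances each term has $s^{\Omega(1)}$ clusters, so far fewer terms produce the same observations.

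The possible clusters, called \emph{phases}, are indexed by the words of a locally testable code. A secret linear space decides which phases are \emph{special}. In a special phase different terms cover mostly different inputs. In every other phase the terms overlap so heavily that the inputs they cover have negligible measure. This leaves room to conceal those inputs under additional terms. The secret space also acts as an authentication code, which prevents the tester from moving to unrelated terms. What remains is an unstructured search for a second special phase.

\paragraph{Related work.} Regarding upper bounds, Chakraborty, Garc\'ia-Soriano and Matsliah \cite{CGM} obtained $\tilde O(s/\eps^2)$ queries and Bshouty \cite{Bsh} obtained $\tilde O(s/\eps)$; see also \cite{BH}. General DNFs were first shown to be testable by Diakonikolas et al.\ \cite{DLM}, and were recently shown to be testable with relative error \cite{CPPS}.

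Regarding lower bounds, reductions from testing parities give roughly $\log s$ queries for general DNFs \cite{DLM,CGM,BBM}. The bound in \cite{Bsh} is described there as almost optimal by appeal to Sa\u{g}lam \cite{Sag}. However, a parity of $k$ variables needs $2^{k-1}$ terms, so this route gives only $\Omega(\log s\log\log s)$, and its instances are not monotone. For monotone DNFs, lower bounds for testing monotonicity \cite{BB,CCCPS} give a power of $\log s$. We know of no earlier superpolylogarithmic bound for this class.

Our construction borrows several standard ideas. It blows up the conflict graph of \cite{FGLSS} to create phases, as in hardness proofs for counting independent sets \cite{DFJ}. The secret space combines packed secret sharing \cite{FY}, bitwise multiplication \cite{Gil} and universal hashing \cite{WC}. Variables are placed at random as in \cite{BB}, and transcripts are compared by Patarin's method \cite{Pat}.

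\section{Preliminaries}

Logarithms are in base $2$. A function $f:\{0,1\}^n\to\{0,1\}$ is $\eps$-far from $g$ if they differ on at least an $\eps$ fraction of inputs. An \emph{$(s,s',\eps)$-tester} is a randomized adaptive algorithm that queries $f$. With probability at least $2/3$, it accepts if $f$ is a monotone DNF with at most $s$ terms, and rejects if $f$ is monotone and $\eps$-far from every DNF with at most $s'$ terms. This asks less than the definition in \cite{PRS}, so our lower bounds apply there too.

A \emph{Poisson sample} with intensity $\nu$ on a finite set contains each element $\omega$ an independent $\mathrm{Poisson}(\nu(\omega))$ number of times. The sum of a function $F$ over the sample has mean $\sum\nu F$ and variance $\sum\nu F^2$.

We write $\odot$ for the coordinatewise product. An \emph{information set} of a linear code over $\F$ is a set $S$ of coordinates such that projection onto $\F^S$ is a bijection. A code is \emph{transitive} if its automorphisms act transitively on its coordinates.

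\section{Hardness of Testing Monotone DNF}\label{sec:hard}

In this section we derive a lower bound from a coding-theoretic object, which we construct in Section~\ref{sec:sys}. One calculation is deferred to Appendix~\ref{app:a}.

Fix constants $0<\delta\le1$ and $0<\eta\le\delta/100$, and let $\gamma=\eta/100$. A \emph{table} is a tuple $A=(A_1,\dots,A_m)$ of affine maps $\F_2^\ell\to\F_2$. For $u\in(\F_2^\ell)^m$ we write $A(u)=(A_p(u_p))_{p\in[m]}$. We call $p$ a \emph{position}.

\begin{definition}
A \textbf{hiding system} with $m$ positions, size $M$ and gap $\Gamma$ consists of the following.
\begin{itemize}
\item[(H1)] An $\F_2$-linear code $\U\subseteq(\F_2^\ell)^m$ with $|\U|\le2^{\eta m/4}$, whose words are called phases. Distinct phases differ in at least $\delta m$ positions.
\item[(H2)] A homogeneous linear system $\Psi$ over $\F_2$ with $M$ variables and equations in total. Its variables include $y=(y_{p,j})_{p\in[m],j\in[\ell]}$. Each equation has one to three variables, and each variable is in at most $\Delta$ equations, for an absolute constant $\Delta$. For every phase $u$ some solution has $y=u$. In any assignment that violates at most $\gamma m/4$ equations, $y$ differs from some phase in at most $\gamma m/2$ positions.
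\item[(H3)] A yes-distribution and a no-distribution on pairs $(R,\K)$, where $R\subseteq\U$ and $\K$ is a linear space of tables of dimension at most $\delta m/100$. We have $|R|\ge\Gamma$ in the first and $|R|=1$ in the second. For $r\in R$ and nonzero $A\in\K$, the word $A(r)$ has weight more than $\gamma m$. For $u\in\U\setminus R$, we have $|\{A(u):A\in\K\}|\le2^{-\eta m}|\K|$.
\item[(H4)] If $(R,\K)$ comes from either distribution and $r$ is uniform in $R$, then $r$ is uniform in $\U$, and the following hold conditionally on $r$. Each phase $u\ne r$ lies in $R$ with probability at most $1/\Gamma$. For each phase $u$, set $I$ of at least $(1-\gamma)m$ positions, and nonzero $z\in\F_2^I$,
\[\Pr[\exists A\in\K: A(u)|_I=z]\le2^{-\delta m/2}.\]
\end{itemize}
\end{definition}

For the rest of the section, fix a hiding system with $M\le m^2$. Constants may depend on $\delta$ and $\eta$, and asymptotics are for $\Gamma\to\infty$. Since $\Gamma\le2^{\eta m/4}$, also $m\to\infty$.

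\subsection{The gadget}

\paragraph{Patterns.} The variables and equations of $\Psi$ are called \emph{sites}. The \emph{states} of a variable are $0$ and $1$, and the states of an equation are its at most four satisfying assignments. A \emph{node} is a site together with one of its states. Two nodes \emph{conflict} if they are different states of one site, or if they belong to an equation and one of its variables and disagree on that variable. Each node conflicts with at least one and at most $O(1)$ nodes.

Each node owns $b=\lceil C_1\log(2M/m)\rceil$ \emph{slots}, for a large constant $C_1$. A \emph{pattern} is a set $E$ of slots, which we regard as erased. Let $a_v$ be the number of erased slots of node $v$. A site is \emph{clean} if it has a node $v$ with $a_v\ge2$ such that $a_{v'}=0$ for all $v'$ in conflict with $v$. This node is unique and gives the state of the site. Let $d(E)$ be the number of sites that are not clean. We call $E$ \emph{good} if $d(E)\le d_0:=\gamma m/(4\Delta)$.

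\begin{lemma}\label{lem:phase}
For a good pattern $E$ there is a unique phase $u$, called the phase of $E$, such that at $(1-\gamma)m$ or more positions $p$ every $y_{p,j}$ is clean with state $u_{p,j}$.
\end{lemma}
\begin{proof}
Assign to each clean variable its state, and assign $0$ to the others. A clean equation whose variables are all clean is satisfied, so at most $\Delta d(E)\le\gamma m/4$ equations are violated. Apply (H2) and discard the at most $d(E)\le\gamma m/2$ positions with a variable that is not clean. Uniqueness holds because $2\gamma<\delta$.
\end{proof}

\paragraph{Faces.} Each slot stores one \emph{payload} bit. For each pair of slots in conflicting nodes there are also $20$ \emph{seed} bits, of which both slots store a copy. Thus slot $i$ takes values in an alphabet $\Sigma_i$ with $100\le|\Sigma_i|\le2^{O(b)}$. Let $N=\sum_i|\Sigma_i|$. Then $100m\le N\le m(2M/m)^{O(1)}$, and there are at most $N/100$ slots.

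A \emph{face} with pattern $E$ assigns values to the slots outside $E$. There are at most $\prod_i(|\Sigma_i|+1)\le2^{N/10}$ faces. We write $\phi\subseteq\psi$ if $\phi$ is a restriction of $\psi$. A face is \emph{consistent} if its copies of each seed agree. The number of consistent faces with pattern $E$ is $2^{h_0(E)}$, where
\[h_0(E)=h_0(\emptyset)-|E|-20\sum_{\{v,v'\}\text{ in conflict}}a_va_{v'}.\]

For $p\in[m]$ and $z\in\F_2^\ell$, let $X_{p,z}$ consist of the slots of the nodes $(y_{p,j},1-z_j)$, $j\in[\ell]$. For a table $A$, let $\cL_A$ be the set of consistent faces with empty pattern in which the payload bits of $X_{p,z}$ sum to $A_p(z)$ for all $p,z$. An affine map is a sum of functions of single bits, so $\cL_A$ is nonempty. It is therefore a coset of the linear space $\cL_0$. Let $h(E)$ be the dimension of the restriction of $\cL_0$ to the slots outside $E$.

\begin{lemma}\label{lem:dim}
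For every pattern, $h(E)\le h_0(E)\le h(E)+m+d(E)$.
\end{lemma}
\begin{proof}
The difference $h_0(E)-h(E)$ is the dimension of the space of payload relations of $\cL_0$ that avoid $E$. All relations are spanned by the sums over the $m$ sets $X_{p,0}$ and the sums over all slots of a site $y_{p,j}$. The latter sums have disjoint supports, and such a support avoids $E$ only if its site is not clean.
\end{proof}

Set $\theta=1-2\eta/\delta\ge0.98$ and $D=\lceil\delta m/10\rceil$, so that $(1-\theta)D=\eta m/5+O(1)$. The purpose of the seeds is to make good patterns dominate. We prove this in Appendix~\ref{app:a}.

\begin{lemma}\label{lem:part}
If $C_1$ is large enough, then
$\sum_{d(E)>d_0}2^{d(E)+\theta h_0(E)}\le2^{-4m}\sum_{d(E)=0}2^{\theta h_0(E)}$.
\end{lemma}

\paragraph{Choosing a threshold.} Take a solution of $\Psi$ with $y=u\in\U$ and add it to all states. This permutes the slots, preserves conflicts and maps $X_{p,z}$ to $X_{p,z+u_p}$. It therefore preserves $d$, $h_0$ and $h$, and shifts the phase of a good pattern by $u$. Hence the number $G(j)$ of good patterns with a given phase and $h(E)\ge j$ does not depend on the phase.

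Choose an integer $t\ge0$ that maximizes $2^{\theta t}G(t)$ over all integers. Put $\Pi=2^tG(t)$ and $C_0=1/(1-2^{\theta-1})$. Note that $\Pi$ is at most the number of faces. For every integer $j$, summing over the good patterns of one phase gives
\begin{equation}\label{eq:Z}
\sum_E\min(2^{h(E)},2^j)\le\sum_{i\le j}2^iG(i)\le2^{\theta t}G(t)\sum_{i\le j}2^{(1-\theta)i}=C_0\,\Pi\,2^{(1-\theta)(j-t)}.
\end{equation}

A pattern $E$ \emph{reads} a phase $u$ if $I_u=\{p:X_{p,u_p}\cap E=\emptyset\}$ has size at least $(1-\gamma)m$. The \emph{reading} at $u$ of a face with this pattern is the vector of its payload sums over $X_{p,u_p}$, $p\in I_u$. A good pattern reads its phase. We say that $E$ is \emph{aligned} with $u$ if some good $E'\supseteq E$ has phase $u$ and $h(E')\ge t-D$. In that case $E$ reads $u$.

\begin{lemma}\label{lem:align}
A pattern $E$ with $h(E)\le t+D$ is aligned with at most one phase.
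\end{lemma}
\begin{proof}
Let $E'$ and $E''$ witness alignment with different phases. By Lemma~\ref{lem:phase}, at least $(\delta-2\gamma)m$ variables are clean in both and have different states in the two. Each has a node with two slots in $E'\setminus E''\subseteq E'\setminus E$. Setting just these two payload bits to $1$ gives an element of $\cL_0$. These elements have disjoint supports, so $h(E)\ge h(E')+(\delta-2\gamma)m>t+D$.
\end{proof}

\paragraph{The formula.} Introduce $N$ \emph{face variables} $z_{i,\sigma}$, one for each slot $i$ and $\sigma\in\Sigma_i$. An input \emph{spells} $\phi$ if the face variables equal to $0$ are exactly the $z_{i,\phi(i)}$. Let $\term(\phi)$ be the conjunction of all other face variables. It is satisfied exactly when the input spells a restriction of $\phi$.

For a set $\T$ of tables and $R\subseteq\U$, let $\W(\T,R)$ be the set of consistent faces whose pattern $E$ satisfies the following.
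\begin{itemize}
\item[(W1)] $h(E)\le t+D$.
\item[(W2)] $E$ is not aligned with any phase in $R$.
\item[(W3)] For each phase $u$ that $E$ reads, the reading equals $A(u)|_{I_u}$ for some $A\in\T$.
\end{itemize}
Each condition survives further erasures, so $\W(\T,R)$ is closed under restriction.

Given an integer $w\ge N$, a random \emph{gadget} $\omega$ is generated as follows.
\begin{enumerate}
\item Draw $(R,\K)$ from the yes- or no-distribution, and let $\T$ be a uniformly random coset of $\K$ in the space of all tables.
\item For each $A\in\T$, draw $2^t$ independent uniform elements of $\cL_A$, called the \emph{anchors} of $A$.
\item Give each anchor $2^w$ \emph{blocks} of $w$ new variables each, and let
\[g_\omega=\bigvee_{\phi\in\W(\T,R)}\term(\phi)\ \vee\bigvee_{\text{anchors }c}\ \bigvee_{\text{blocks }\beta\text{ of }c}\Big(\term(c)\wedge\bigwedge_{z\in\beta}z\Big).\]
\item Place the variables: replace each by an independent uniform choice among $x_1,\dots,x_n$.
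\end{enumerate}

Each pair $(A,r)\in\T\times R$ defines a \emph{view} $V$ of $\omega$. It records $A$, $r$, the anchors of $A$, and the placement of their blocks and of the face variables. We regard $V$ as a gadget with $\T=\{A\}$ and $R=\{r\}$, which defines $g_V$.

A face \emph{touches} a gadget or view if it lies in the corresponding set $\W$ or is a restriction of one of its anchors. It \emph{hits} $V$ if it is a restriction of an anchor of $A$ and its pattern $E$ is good, has phase $r$, and has $h(E)\ge t-D$. It is \emph{stray} if it touches $\omega$ but hits no view of $\omega$. We use the same words for an input that spells such a face.

By \eqref{eq:Z}, a view has at most $C_0\Pi$ hits. A hit lies outside $\W(\T,R)$ by (W2). By (H3), it is not a restriction of an anchor of another table. Call a hit \emph{private} if $h(E)\ge t$ and it is a restriction of exactly one anchor. An anchor accounts for at most $G(t)$ private hits of a view. Since $(1-2^{-t})^{2^t-1}\ge1/3$, a view has at least $\Pi/3$ private hits in expectation over its anchors.

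\begin{lemma}\label{lem:stray}
Every gadget has at most $2^{-\eta m/10}|R||\T|\Pi$ stray faces.
\end{lemma}
\begin{proof}
We count by pattern. If $h(E)>t+D$, a touching face with pattern $E$ is a restriction of an anchor, so there are at most $|\T|2^t\le2^{t+D}$ of them.

\emph{Patterns that are not good.} By the previous remark and Lemma~\ref{lem:dim}, the number of touching faces with pattern $E$ is at most
\[2^{m+d(E)}\min(2^{h(E)},2^{t+D})\le2^{m+(1-\theta)(t+D)}\,2^{d(E)+\theta h_0(E)}.\]
Since $h_0(\emptyset)$ is polynomial in $m$, we also have
\[\sum_{d(E)=0}2^{\theta h_0(E)}\le2^m|\U|\sum_{j=0}^{h_0(\emptyset)}2^{\theta j}G(j)\le2^{3m/2}\,2^{\theta t}G(t).\]
By Lemma~\ref{lem:part}, these patterns contribute at most $2^{-3m/2+(1-\theta)D}\Pi\le2^{-m}\Pi$.

\emph{Good patterns with phase $u\notin R$.} The number of consistent faces with pattern $E$ and a given reading at $u$ is $2^{h_0(E)-|I_u|}\le2^{h(E)+2\gamma m}$. By (H3), touching faces have at most $2^{-\eta m}|\T|$ different readings. As $D\ge\eta m$, their number is at most $2^{(2\gamma-\eta)m}|\T|\min(2^{h(E)},2^{t+D})$, whether or not $h(E)\le t+D$. By \eqref{eq:Z}, the total over all $E$ and $u$ is at most
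\[|\U|\,2^{(2\gamma-\eta)m+(1-\theta)D}C_0|\T|\Pi=O(2^{-\eta m/2})|\T|\Pi.\]

\emph{Good patterns with phase in $R$.} If $h(E)\ge t-D$ then (W2) fails, so every touching face is a hit. Each other pattern has at most $|\T|2^{h(E)+2\gamma m}$ touching faces. By \eqref{eq:Z} with $j=t-D$, these contribute at most
\[2^{2\gamma m-(1-\theta)D}C_0|R||\T|\Pi=O(2^{-\eta m/6})|R||\T|\Pi.\qedhere\]
\end{proof}

\subsection{The hard distributions}

Let $s\ge2^{2N}$, $n\ge s^3$, $Q=\lfloor\Gamma^{1/20}\rfloor$ and $\Lambda=2^N/(8C_0\Pi)$. Note that $2^m=o(\Lambda)$ and $\Lambda2^t\le2^N$. Let $w$ be the largest integer such that $T:=\Lambda2^{t+w}\le s\sqrt\Gamma$. Then $w\ge N$ and $sQ=o(T)$.

In either case, yes or no, let $\nu(\omega)$ be the probability of the gadget $\omega$ multiplied by $\Lambda/(|R||\T|)$. Take a Poisson sample with intensity $\nu$, and let $f$ be the disjunction of the formulas $g_\omega$ in the sample. This function is monotone. For every $F$,
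\begin{equation}\label{eq:mass}
\sum_\omega\nu(\omega)\sum_{\text{views }V\text{ of }\omega}F(\omega,V)=\Lambda\,\E[F(\omega,V)],
\end{equation}
where on the right $V$ is a uniform view of a random gadget $\omega$. In particular, the expected number of views is $\Lambda$ in both cases.

\begin{lemma}\label{lem:gap}
With probability $1-o(1)$, $f$ has at most $s$ terms in the yes case, and is $\eps$-far from every DNF with at most $sQ$ terms in the no case, where $\eps=1/(1000C_0)$.
\end{lemma}
\begin{proof}
A gadget has at most $2^N+|\T|2^{t+w}\le2|\T|2^{t+w}$ terms. In the yes case the expected number of terms is thus at most $2T/\Gamma=o(s)$, and Markov's inequality applies.

Consider the no case. A gadget has at most $2^m=o(\Lambda)$ views, each with at most $\Pi$ private hits. By Chebyshev's inequality, with probability $1-o(1)$ the sample has at most $2\Lambda$ views and at least $\Lambda\Pi/4$ private hits. There are then $O(Tw)=o(\sqrt n)$ variables to place, so with probability $1-o(1)$ they are placed injectively. Fix such a sample. By Lemma~\ref{lem:stray}, a uniform input touches some gadget with probability at most $2\Lambda\cdot2C_0\Pi2^{-N}=1/2$.

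Let $f'$ be a DNF with at most $sQ$ terms. Delete its terms of width more than $\log T+N$, which changes it on at most a $2^{-N}$ fraction of inputs. The remaining terms have width at most $3w$, so at most $3sQ=o(T)$ blocks have all their variables appearing in $f'$. Call the other blocks \emph{missed}. Mark one variable in every block, choosing one that does not appear in $f'$ if the block is missed.

For a block $\beta$ of an anchor $c$, let $Y_\beta$ be the set of inputs that satisfy three conditions:
\begin{itemize}
\item they spell a private hit $\phi\subseteq c$ and touch no other gadget;
\item all variables of $\beta$ are $1$;
\item every other block of $c$ has an unmarked variable equal to $0$.
\end{itemize}
If $c$ has $k_c$ private hits, the measure of $Y_\beta$ is at least
\[k_c2^{-N}\cdot\tfrac12\cdot2^{-w}(1-2^{1-w})^{2^w}\ge k_c2^{-N-w}/20.\]
For $x\in Y_\beta$, let $x'$ be $x$ with the marked variable of $\beta$ flipped. Then $f(x)=1$ and $f(x')=0$. Either input determines $\beta$, so all these pairs are disjoint. If $\beta$ is missed, then $f'$ errs on $x$ or on $x'$. Its error is therefore at least
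\[\frac{2^w\Lambda\Pi/4-o(T)G(t)}{20\cdot2^{N+w}}=\frac{1-o(1)}{640C_0}.\qedhere\]
\end{proof}

\subsection{Indistinguishability}

Let $V$ be a uniform view of a random gadget $\omega$. Its phase $r$ is uniform by (H4), and its table $A$ is uniform and independent of $(R,\K,r)$. So $V$ has the same law $\mu$ in the two cases, and the bounds of (H4) hold conditionally on $V$.

An input $x$ is \emph{faithful} for $(\omega,V)$ if $g_\omega(x)=g_V(x)$, if $x$ touches $\omega$ exactly when it touches $V$, and if $x$ hits no other view of $\omega$.

\begin{lemma}\label{lem:faith}
Conditioned on $V$, any fixed input is faithful with probability at least $1-3/\Gamma$.
\end{lemma}
\begin{proof}
An input that spells no face is faithful. Otherwise $V$ determines the face $\phi$ and its pattern $E$. Consider three events.
\begin{itemize}
\item[(a)] If $E$ is good, its phase is not in $R\setminus\{r\}$. If $h(E)\le t+D$, then $E$ is aligned with no phase in $R\setminus\{r\}$.
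\item[(b)] For each $u$ that $E$ reads, if the reading equals $A'(u)|_{I_u}$ for some $A'\in\T$, then it equals $A(u)|_{I_u}$.
\item[(c)] If $h(E)>t+D$, then $\phi$ is not a restriction of an anchor of any $A'\ne A$.
\end{itemize}
By Lemma~\ref{lem:align} and (H4), event (a) fails with probability at most $2/\Gamma$. By (H4) and $\T=A+\K$, event (b) fails with probability at most $|\U|2^{-\delta m/2}$. An anchor of $A'\neq A$ extends $\phi$ with probability at most $2^{-h(E)}$, so (c) fails with probability at most $2^{\delta m/100-D}$. Since $\Gamma\le2^{\delta m/400}$, the sum is at most $3/\Gamma$.

Assume all three events hold. By (a) and (b), $\phi\in\W(\T,R)$ if and only if $\phi\in\W(\{A\},\{r\})$. Suppose that $\phi$ is a restriction of an anchor of some $A'\ne A$. Then it is consistent and satisfies (W3), and it satisfies (W1) by (c). If $E$ read $r$, then (b) would make $(A+A')(r)$ vanish on $I_r$, contradicting (H3). Together with (a), this gives (W2). So $\phi\in\W(\T,R)$.

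It follows that the anchors of other tables affect neither the value nor touching, and give no hit. Finally, (a) excludes hits on the other views with table $A$.
\end{proof}

\begin{lemma}\label{lem:ind}
For a deterministic algorithm with at most $Q$ queries, the acceptance probabilities in the yes and no cases differ by $o(1)$.
\end{lemma}
\begin{proof}
\emph{Removing dense queries.} If a fraction $p$ of the bits of $x$ are $1$, the random placement makes the variables of a gadget independent bits of bias $p$. A face that assigns $j\le N/100$ slots is spelled with probability $p^{N-j}(1-p)^j$, which increases in $p$ on $[0,0.99]$. Let $p_0=(1+4\ln Q/N)/2\le0.505$. At $p=p_0$ this probability lies between $Q^22^{-N}$ and $Q^42^{-N}$.

Call $x$ \emph{dense} if $p>p_0$. At bias $p_0$, some block of a given anchor is all ones with probability at least $1/2$. Counting private hits and using monotonicity, a dense $x$ satisfies
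\[\nu\{\omega:g_\omega(x)=1\}\ge\Lambda\cdot\tfrac{\Pi}{3}\cdot Q^22^{-N}\cdot\tfrac12=\Omega(Q^2).\]
So $f(x)=0$ with probability $e^{-\Omega(Q^2)}$. The algorithm's decision tree has fewer than $2^Q$ queries. Answering all its dense queries by $1$ therefore changes its acceptance probability by $o(1)$, and we may assume that it makes none.

For any other input $x$, Lemma~\ref{lem:stray} and \eqref{eq:mass} give
\begin{equation}\label{eq:rates}
\Lambda\mu\{V:x\text{ hits }V\}\le Q^4,\qquad \nu\{\omega:x\text{ is stray for }\omega\}\le Q^42^{-\eta m/10}.
\end{equation}

\emph{An ideal experiment.} When the algorithm makes its $i$th query $x^i$, let $\cH_i$ be the set of views that $x^i$ hits and that no earlier query touches. Draw a Poisson sample with intensity $\Lambda\mu$ on $\cH_i$. Answer with the disjunction of $g_V(x^i)$ over all views drawn so far. This experiment is the same in both cases.

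A transcript $\tau$ lists the samples. It determines the queries, the disjoint union $\cH=\bigcup_i\cH_i$, and the multiplicities $k_V$. Its ideal probability is
\[P(\tau)=e^{-\Lambda\mu(\cH)}\prod_{V\in\cH}\frac{(\Lambda\mu(V))^{k_V}}{k_V!}.\]
By \eqref{eq:rates}, $|\tau|=\sum_Vk_V$ has expectation at most $Q^5$.

\emph{Comparison.} Fix $\tau$, its queries, and one of the two cases. Let $\mathcal G$ be the set of gadgets touched by some query. For $V\in\cH$, let $\mathcal G_V\subseteq\mathcal G$ consist of the gadgets $\omega$ that have $V$ as a view and for which all queries are faithful for $(\omega,V)$. These sets are disjoint, because $V$ is the only view of such a gadget that is hit. By \eqref{eq:mass} and Lemma~\ref{lem:faith},
\[\nu(\mathcal G_V)\ge(1-3Q/\Gamma)\Lambda\mu(V).\]
For a gadget in $\mathcal G$, the first query that touches it is stray or hits a view $V$. In the second case, either some query is unfaithful or $V\in\cH$. Using \eqref{eq:mass}, \eqref{eq:rates}, Lemma~\ref{lem:faith} and $Q^5\le2^{\eta m/16}$, we get
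\[\nu(\mathcal G)\le Q^52^{-\eta m/10}+Q^5\cdot\frac{3Q}{\Gamma}+\Lambda\mu(\cH)=\Lambda\mu(\cH)+o(1).\]

Let $\mathcal E_\tau$ be the event that the real sample has exactly $k_V$ gadgets in each $\mathcal G_V$ and no other gadget in $\mathcal G$. On this event $f$ gives the same answers as the ideal experiment, since a view in $\cH_i$ is untouched before query $i$. The real sample determines the queries and then the multiplicities, so the events $\mathcal E_\tau$ are disjoint. Uniformly in $\tau$,
\[\Pr[\mathcal E_\tau]=e^{-\nu(\mathcal G)}\prod_{V\in\cH}\frac{\nu(\mathcal G_V)^{k_V}}{k_V!}\ge\Big(1-o(1)-\frac{3Q|\tau|}{\Gamma}\Big)P(\tau).\]
Sum this over accepting transcripts, and separately over rejecting ones. As $Q^6/\Gamma=o(1)$, the real and ideal acceptance probabilities differ by $o(1)$.
\end{proof}

Averaging Lemma~\ref{lem:ind} over the coins of a tester and combining it with Lemma~\ref{lem:gap} proves the main result of this section.

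\begin{theorem}\label{thm:red}
For all $\delta,\eta$ as above there are $C,\eps>0$ with the following property. Suppose that a hiding system has $m$ positions, size $M\le m^2$ and gap $\Gamma\ge C$, and let $Q=\lfloor\Gamma^{1/20}\rfloor$. If $\log s\ge m(2M/m)^C$ and $n\ge s^3$, then every $(s,sQ,\eps)$-tester makes more than $Q$ queries.
\end{theorem}

\section{Constructing Hiding Systems}\label{sec:sys}

In this section we give two constructions with a common outline. Let $\F$ be a field of size $q$ and characteristic $2$. Let $\mathcal C_1,\mathcal C_2,\mathcal C_3\subseteq\F^L$ be linear codes of distance at least $\delta L$ with $\mathcal C_1\odot\mathcal C_2\subseteq\mathcal C_3$. The phases form an $\F_2$-subspace of $\mathcal C_1^j$. A phase $u=(u^1,\dots,u^j)$ has the symbol $u(i)\in\F^j\cong\F_2^\ell$ at coordinate $i\in[L]$. We repeat each coordinate $m/L$ times to obtain $m$ positions.

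\paragraph{The secret space.} A \emph{probe} consists of an information set $S$ of $\mathcal C_2$ and an $\F$-affine map $\alpha_i:\F^j\to\F$ for each $i\in S$. The \emph{score} of $u$ is the number of $i\in S$ with $\alpha_i(u(i))=0$. Scores are added over a list of probes.

\begin{lemma}\label{lem:probe}
Assume (H1) and that $m$ is large. Consider a list of $J$ probes with
\[J(\dim\mathcal C_2+\dim\mathcal C_3)\log q\le\delta m/100.\]
Suppose that the phases in $R$ have score $0$ and all others have score at least $\eta m/\log q$. Then there is a distribution on spaces $\K$, depending only on the list, that meets the conditions on $\K$ in (H3) and the displayed bound in (H4).
\end{lemma}
\begin{proof}
A \emph{key} for a probe is a tuple $(\kappa,K_1,\dots,K_j,K_0)\in\F^S\times\mathcal C_2^j\times\mathcal C_3$ such that
\[K_0(i)+\sum_{a=1}^jK_a(i)v_a=\kappa(i)\alpha_i(v)\qquad\text{for all }i\in S,\ v\in\F^j.\]
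Since $S$ is an information set, each $\kappa$ determines unique $K_1,\dots,K_j$ that match the linear parts. The keys thus form a space of dimension at most $\dim\mathcal C_2+\dim\mathcal C_3$.

The \emph{output} of the key at $u$ is $K_0+\sum_aK_a\odot u^a\in\mathcal C_3$. If it vanishes, then $\kappa(i)\alpha_i(u(i))=0$ on $S$. Conversely, every such $\kappa$ gives exactly one key with zero output, by taking $K_0=\sum_aK_a\odot u^a$. So the keys with zero output at $u$ have $\F$-dimension equal to the score of $u$.

Let $\mathcal P$ be the direct sum of the key spaces of all probes, so $|\mathcal P|\le2^{\delta m/100}$. For $\pi\in\mathcal P$ and $i\in[L]$, let $\pi_i(v)\in\F^J$ list the values $K_0(i)+\sum_aK_a(i)v_a$. For each position $p$, a copy of coordinate $i$, choose an independent uniform $\F_2$-linear map $\chi_p:\F^J\to\F_2$ and set $A^\pi_p=\chi_p\circ\pi_i$. Let $\K=\{A^\pi:\pi\in\mathcal P\}$.

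If $\pi$ has zero output at $u$, then $A^\pi(u)=0$. Otherwise at least $\delta m$ bits of $A^\pi(u)$ are independent and uniform. In that case $A^\pi(u)$ has weight at most $\gamma m$ with probability at most $2^{-0.9\delta m}$. It equals a given $z$ on $(1-\gamma)m$ given positions with probability at most $2^{-(\delta-\gamma)m}$.

Every nonzero $\pi$ has nonzero output at each $r\in R$. By a union bound, with probability at least $1/2$ all these words $A^\pi(r)$ have weight more than $\gamma m$. Condition on this event. Then $\pi\mapsto A^\pi$ is injective, and the score bound gives the rest of (H3). The probability in (H4) is at most $2|\mathcal P|2^{-(\delta-\gamma)m}\le2^{-\delta m/2}$.
\end{proof}

\paragraph{The linear system.} The next lemma is the degree reduction of \cite{PY}. We include its proof in Appendix~\ref{app:b}.

\begin{lemma}\label{lem:deg}
Let $\Psi_0$ be a homogeneous system over $\F_2$ with $M_0$ variable occurrences, whose variables include the bits of a word in $(\F^j)^L$. Suppose that every phase extends to a solution. Suppose also that whenever at most $e_0$ equations are violated, the word is within $\gamma L/4$ coordinates of a phase. Then (H2) holds with $M=O(m\ell+M_0\lceil m/e_0\rceil)$.
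\end{lemma}

\subsection{A system of linear size}

We use the following form of \cite[Theorem 1.3]{MLTC}.

\begin{fact}
There are constants $\rho,\delta>0$ and a fixed finite field $\F$ of characteristic $2$ such that, for infinitely many $L$, there are transitive linear codes $\mathcal C_1,\mathcal C_2,\mathcal C_3\subseteq\F^L$ with $\mathcal C_1\odot\mathcal C_2\subseteq\mathcal C_3$. Each has dimension at least $\rho L$ and distance at least $\delta L$. Each has an $O(1)$-query tester that always accepts codewords and rejects a word at relative distance $\alpha$ with probability $\Omega(\alpha)$.
\end{fact}

\begin{theorem}
There are $c,\eps>0$ such that, for infinitely many $s$ and all $n\ge s^3$, every $(s,s^{1+c},\eps)$-tester makes at least $s^c$ queries.
\end{theorem}
\begin{proof}
The image of an information set of $\mathcal C_2$ under a random automorphism contains each coordinate with probability at least $\rho$. Hence some family $\mathcal S$ of $O(1)$ information sets covers all but $\delta L/2$ coordinates. Also, any $\delta L$ coordinates include $\rho\delta L$ from one information set. This is our only use of transitivity.

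Let $j=\lceil2/\rho\rceil$, let all of $\mathcal C_1^j$ be phases, and draw a uniform phase $r$.

In the yes case, draw $P_1,\dots,P_j$ uniformly from $\mathcal C_2$. Put $H(u)=\sum_aP_a\odot u^a\in\mathcal C_3$ and $R=\{u:H(u)=H(r)\}$. Then $|R|\ge q^{j\rho L-L}\ge q^L$. If $u\ne r$, some $u^a+r^a$ has at least $\delta L$ nonzero coordinates, and $P_a$ is uniform on $\rho\delta L$ of them. So $u\in R$ with probability at most $1/\Gamma$, where $\Gamma=q^{\rho\delta L}$. For each $S\in\mathcal S$ and nonzero $\sigma\in\F$, use the probe
\[\alpha_i(v)=\sum_aP_a(i)v_a+H(r)(i)+\sigma.\]

In the no case let $R=\{r\}$, and use the probes $\alpha_i(v)=v_a+r^a(i)+\sigma$ for all $a\in[j]$, $S\in\mathcal S$ and $\sigma\ne0$.

In both cases the phases in $R$ have score $0$. By the distance of $\mathcal C_3$ or $\mathcal C_1$, all others have score at least $\delta L/2$. Repeat the list $\lceil8j/\delta\rceil$ times to raise this to $4jL$. The list still has $O(1)$ probes.

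Let $m/L$ be a large constant integer and define $\eta$ by $\eta m=4jL\log q$. Then $\eta\le\delta/100$, (H1) holds, and Lemma~\ref{lem:probe} applies. Given the $P_a$, the list depends on $r$ only through $R$. So $r$ is uniform in $R$ given $(R,\K)$, and (H3) and (H4) follow.

By \cite{BHR}, a tester for a linear code can be turned into one that checks random linear constraints of the code, with the same number of queries. So there is a distribution on parity checks of $\mathcal C_1$ of weight $O(1)$ that rejects, with constant probability, every word at relative distance at least $\gamma/(4j)$. Sample $O(L)$ checks. By a Chernoff bound and a union bound over the $q^L$ words, we may assume that every such word violates $\Omega(L)$ of them. Impose these checks, written over $\F_2$, on each of the $j$ components. Lemma~\ref{lem:deg} gives (H2) with $M=O(m)$.

We have $\Gamma=2^{\Omega(m)}$, so Theorem~\ref{thm:red} applies with $\log s=\Theta(m)$ and $Q=s^{\Omega(1)}$.
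\end{proof}

\subsection{A system from Reed--Solomon codes}

Let $\mathrm{RS}_k\subseteq\F^q$ consist of the evaluations on $\F$ of the polynomials of degree less than $k$. We use the proofs of proximity of Ben-Sasson and Sudan \cite{BS}.

\begin{fact}
In characteristic $2$, the code $\mathrm{RS}_k$ has a nonadaptive verifier with $q\polylog q$ random strings that makes $\polylog q$ queries to a word and to a proof in $\F^{q\polylog q}$. Each codeword has a proof, linear in the codeword, that is always accepted. A word at relative distance $\alpha$ is rejected with probability at least $\alpha/\polylog q$, whatever the proof.
\end{fact}

\begin{theorem}
There are $C,\eps>0$ such that, for every large $s$, all $n\ge s^3$ and $c=(\log\log s)^{-C}$, every $(s,s^{1+c},\eps)$-tester makes at least $s^c$ queries.
\end{theorem}
\begin{proof}
Let $m=L=q=2^\lambda$ be large. Set $k=4\lfloor q/(10^5\lambda^2)\rfloor$, $\delta=1/2$ and $\eta=10^{-5}$. Take $\mathcal C_1=\mathcal C_2=\mathrm{RS}_k$ and $\mathcal C_3=\mathrm{RS}_{2k}$. Fix a set $S\subseteq\F$ of size $k$ and a basis $\zeta_1,\dots,\zeta_\lambda$ of $\F$ over $\F_2$.

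Encode $W\in\mathrm{RS}_{k/4}$ by the polynomials $U_1,\dots,U_\lambda\in\mathrm{RS}_k$ whose values at each $i\in S$ are the bits of $W(i)$ in this basis. A phase $u$ is the encoding of a triple $(W^u_1,W^u_2,W^u_3)$. The encoding is $\F_2$-linear and $\log|\U|=3k\lambda/4=o(m)$, so (H1) holds.

Draw a uniform phase $r$. In the yes case draw uniform $P_1,P_2,P_3\in\mathrm{RS}_{k/4}$, and let
\[z_u=\sum_aP_a(W^u_a+W^r_a)\in\mathrm{RS}_{k/2},\qquad R=\{u:z_u=0\}.\]
With $\Gamma=q^{k/4}$, we have $|R|\ge\Gamma$, and each $u\ne r$ is in $R$ with probability at most $1/\Gamma$.

By the Gilbert--Varshamov bound, there are $10\lambda$ $\F_2$-linear maps $\chi:\F\to\F_2$ such that each nonzero element is sent to $1$ by at least $\lambda$ of them. For $i\in S$, the value $\chi(z_u(i))+1$ is an $\F_2$-affine function of the binary vector $u(i)$. The same expression over $\F$ defines $\alpha_i$, giving one probe for each $\chi$. Phases in $R$ have score $0$. All others have score at least $k\lambda/2\ge\eta m/\lambda$, since $z_u$ has fewer than $k/2$ roots.

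In the no case let $R=\{r\}$, and use such probes for each of the three polynomials $W^u_a+W^r_a$. There are at most $30\lambda$ probes in either case, and $90k\lambda^2\le\delta m/100$. As before, Lemma~\ref{lem:probe} gives (H3) and (H4).

For (H2), let $Z_S$ be the vanishing polynomial of $S$. Polynomials $U_1,\dots,U_\lambda\in\mathrm{RS}_k$ encode $W$ exactly when there are $Y_1,\dots,Y_\lambda\in\mathrm{RS}_k$ with
\[U_a^2+U_a=Z_SY_a\quad(a\in[\lambda]),\qquad\sum_a\zeta_aU_a=W.\]
The variables of $\Psi_0$ are the evaluation tables of these polynomials, for all three components, together with a proof of proximity for each. We impose the displayed identities, which are $\F_2$-linear, at every point of $\F$. For each random string of each verifier, we also require the queried symbols to lie in the projection of the linear space of codewords with their proofs. These equations imply acceptance. We may assume that each verifier has at least $q$ random strings.

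Now $M_0=q\polylog q$, and every phase extends to a solution. Suppose that at most $e_0=q/\lambda^{C'}$ equations fail, for a large constant $C'$. Then each of the $O(\lambda)$ evaluation tables is within $q/\lambda^2$ points of a polynomial of the right degree. These polynomials satisfy the identities at $q-o(q)>2k$ points, hence everywhere. So they define a phase, which agrees with the word on all but $o(q)$ coordinates. Lemma~\ref{lem:deg} gives $M=m\polylog m$.

Given $s$, Theorem~\ref{thm:red} thus applies for some power of two $m\ge\log s/(\log\log s)^{O(1)}$. Since $\log\Gamma=\Omega(m/\log m)$, the result follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BB} A. Belovs and E. Blais. A polynomial lower bound for testing monotonicity. \emph{STOC}, 2016.
\bibitem{BHR} E. Ben-Sasson, P. Harsha and S. Raskhodnikova. Some 3CNF properties are hard to test. \emph{SIAM J. Comput.} 35(1), 2005.
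\bibitem{BS} E. Ben-Sasson and M. Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.} 38(2), 2008.
\bibitem{BBM} E. Blais, J. Brody and K. Matulef. Property testing lower bounds via communication complexity. \emph{Comput. Complexity} 21(2), 2012.
\bibitem{Bsh} N. H. Bshouty. Almost optimal testers for concise representations. arXiv:1904.09958, 2019.
\bibitem{BH} N. H. Bshouty and G. Haddad. Classes testable with $O(1/\epsilon)$ queries for $\epsilon$ below an $n$-independent threshold. arXiv:2604.05615, 2026.
\bibitem{CGM} S. Chakraborty, D. Garc\'ia-Soriano and A. Matsliah. Efficient sample extractors for juntas with applications. \emph{ICALP}, 2011.
\bibitem{CCCPS} M. Chen, X. Chen, H. Cui, W. Pires and J. Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558, 2025.
\bibitem{CPPS} X. Chen, W. Pires, T. Pitassi and R. A. Servedio. DNF formulas are efficiently testable with relative error. arXiv:2601.16076, 2026.
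\bibitem{DLM} I. Diakonikolas, H. K. Lee, K. Matulef, K. Onak, R. Rubinfeld, R. A. Servedio and A. Wan. Testing for concise representations. \emph{FOCS}, 2007.
\bibitem{DFJ} M. Dyer, A. Frieze and M. Jerrum. On counting independent sets in sparse graphs. \emph{SIAM J. Comput.} 31(5), 2002.
\bibitem{FGLSS} U. Feige, S. Goldwasser, L. Lov\'asz, S. Safra and M. Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM} 43(2), 1996.
\bibitem{FY} M. Franklin and M. Yung. Communication complexity of secure computation. \emph{STOC}, 1992.
\bibitem{Gil} N. Gilboa. Two party RSA key generation. \emph{CRYPTO}, 1999.
\bibitem{MLTC} \emph{Good multiplicative locally testable codes from coset complexes over matrix algebras}. Preprint, arXiv:2612.16305, 2026.
\bibitem{PY} C. H. Papadimitriou and M. Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. Syst. Sci.} 43(3), 1991.
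\bibitem{PRS} M. Parnas, D. Ron and A. Samorodnitsky. Testing basic Boolean formulae. \emph{SIAM J. Discrete Math.} 16(1), 2002.
\bibitem{Pat} J. Patarin. The ``coefficients H'' technique. \emph{Selected Areas in Cryptography}, 2008.
\bibitem{Sag} M. Sa\u{g}lam. Near log-convexity of measured heat in (discrete) time and consequences. \emph{FOCS}, 2018.
\bibitem{WC} M. N. Wegman and J. L. Carter. New hash functions and their use in authentication and set equality. \emph{J. Comput. Syst. Sci.} 22(3), 1981.
\end{thebibliography}

\appendix
\section{Missing Analysis for the Gadget (Section~\ref{sec:hard})}\label{app:a}

\begin{proof}[Proof of Lemma~\ref{lem:part}]
Give a pattern the weight
\[2^{\theta(h_0(E)-h_0(\emptyset))}=\prod_v2^{-\theta a_v}\prod_{\{v,v'\}\text{ in conflict}}2^{-20\theta a_va_{v'}}.\]
Summed over its erasures, a clean site with a given state contributes
\[B=\sum_{a\ge2}\binom ba2^{-\theta a}\ge(3/2)^b-1-b\ge2^{b/2}.\]
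Let $\Psi$ have $Z$ solutions. The patterns with $d(E)=0$ have total weight $ZB^M$.

Fix a set of $d$ sites, and consider the patterns in which exactly these sites are not clean. At most $\Delta d$ equations belong to this set or contain a variable in it. The assignment from Lemma~\ref{lem:phase} satisfies all other equations and determines their states. By linearity there are at most $Z2^{\Delta d}$ such assignments. Hence there are at most $Z8^{\Delta d}$ choices for the states of all clean sites.

Split each conflict factor equally between its two nodes. Let $v$ be a node of a site that is not clean. If $a_v\ge2$, some node in conflict with $v$ has an erasure, so $v$ receives a factor of at most $2^{-10\theta a_v}\le2^{-9a_v}$. Summed over its erasures, $v$ contributes at most $b+(1+2^{-9})^b\le2^{b/20}$. Its site contributes at most $2^{b/5}\le B2^{-0.3b}$.

The ratio of the two sums in the lemma is therefore at most
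\[\sum_{d>d_0}\binom Md\big(2\cdot8^\Delta2^{-0.3b}\big)^d\le\sum_{d>d_0}\Big(\frac{2e8^\Delta M}{d_0}\,2^{-0.3b}\Big)^d\le\sum_{d>d_0}2^{-bd/5}\le2^{-4m}.\]
The last two steps hold for large $C_1$, because $d_0=\Theta(m)$ and $b\ge C_1\log(2M/m)$.
\end{proof}

\section{Missing Analysis for Hiding Systems (Section~\ref{sec:sys})}\label{app:b}

\begin{proof}[Proof of Lemma~\ref{lem:deg}]
Introduce partial sums so that every equation has at most three variables. A violated original equation forces a violation among its pieces, so the hypotheses are preserved.

Make $\lceil m/e_0\rceil$ copies of each equation, each on fresh copies of its variables. Add $m/L$ further copies of each bit of the word, to serve as the variables $y_{p,j}$. Join the copies of each variable by equalities along a constant-degree graph with edge expansion at least $1$. The resulting system has the stated size and bounded degree, and every phase extends to a solution.

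Suppose that an assignment violates at most $\gamma m/4$ equations. By expansion, at most $\gamma m/4$ copies differ from the majority value of their variable. If the majority assignment violates an equation, then each copy of that equation is violated or contains a minority copy. So the majority assignment violates at most $(\gamma m/2)/\lceil m/e_0\rceil\le e_0$ equations. Its word is then within $\gamma L/4$ coordinates, that is, $\gamma m/4$ positions, of a phase. The minority copies affect at most $\gamma m/4$ further positions.
\end{proof}

\end{document}
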